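\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Sph}{\mathbb{S}}

\begin{document}
\title{Koszulity of Milnor rings via the rank filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ell$ be a prime and $F$ be a field which contains a primitive $\ell$-th root of unity or has characteristic $\ell$. Positselski's conjecture predicts that the Milnor ring of $F$ modulo $\ell$ is Koszul. We prove that its off-diagonal groups $\Tor_{i,n}$ vanish for $3i\leq 2n+4$ and $n\leq \ell-2$. In particular, the conjecture holds up to weight seven for all such fields and all $\ell\geq 11$. The full conjecture is not proved here.
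\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field, $\ell$ be a prime and $k=\mathbb{F}_\ell$. Denote by $R=K^M_*(F)/\ell$ the Milnor ring of $F$ modulo $\ell$. It is generated by $V=F^\times/F^{\times \ell}$, subject to the Steinberg relations. We write $\Tor^R_{i,n}$ for the part of $\Tor_i^R(k,k)$ of internal degree $n$, and call $n$ the \emph{weight}. These groups are zero for $i>n$. The algebra $R$ is \emph{Koszul} if they are also zero for $i<n$.

Assume that $F$ contains a primitive $\ell$-th root of unity. Then $R$ is the Galois cohomology ring of $F$ by the norm residue theorem \cite{Voe}. Positselski's conjecture, which goes back to his work with Vishik \cite{PV}, asserts that $R$ is Koszul; see \cite{Pos11, Pos14}. It governs the $K(\pi,1)$-property of mixed Tate motives with finite coefficients \cite{Pos11}, and the same question arises in characteristic $\ell$. The conjecture is known for local and global fields \cite{Pos14}, and when the maximal pro-$\ell$ Galois group is of elementary type \cite{MPPT}. These proofs depend on an explicit description of $R$.

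For an arbitrary field, the presentation of $R$ gives the required vanishing for $i\leq 2$. We know of no earlier result for arbitrary fields which covers $\Tor^R_{4,5}$, or which bounds the weights of the higher syzygies linearly. Our main result does both, for weights below the prime.

\vskip 10pt

\noindent {\bf Theorem A.}\quad \emph{Let $F$ be a field which contains a primitive $\ell$-th root of unity or has characteristic $\ell$. Let $i<n\leq \ell-2$. Then
$$\Tor^R_{i,n}=0 \quad \mbox{whenever} \quad 3i\leq 2n+4.$$
In particular, $R$ is Koszul up to weight seven if $\ell\geq 11$, and up to weight five if $\ell=7$.}

\vskip 5pt

Theorem A falls short of the conjecture in two respects: (i) the weight is at most $\ell-2$; (ii) from weight eight on, a strip next to the diagonal is left undecided, starting with $\Tor^R_{7,8}$. On the other hand, it imposes no condition on the size or the cohomological dimension of $F$. As an application, the graded group algebra of the maximal pro-$\ell$ Galois group is the quadratic dual of $R$ up to degree eight when $\ell\geq 11$; see Corollary~\ref{cor:galois}. This answers a question of \cite{MPPT} in these degrees.

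The proof also controls $R$ as a module over the exterior algebra $\Lambda=\Lambda(V)$. A linear resolution of the Steinberg ideal, as considered in \cite{Pos05}, would confine the following groups to $n=j+1$.

\vskip 10pt

\noindent {\bf Theorem B.}\quad \emph{Let $F$ be as in Theorem A and $1\leq n\leq \ell-2$. Then $\Tor_j^\Lambda(R,k)_n=0$ whenever $3j\leq 2n-2$.}

\vskip 5pt

The method combines two known facts. A bundle of rank less than $n$ has no $n$-th Chern class; this was exploited by Suslin \cite{Sus}. Moreover, the $r$-th layer of Rognes's rank filtration \cite{Rog} on the $K$-theory of an infinite field starts in degree $2r-2$, by a theorem of Galatius, Kupers and Randal-Williams \cite{GKRW2}. The closest work is that of Kupers, Rudenko and Sierra \cite{KRS}, who use this filtration and this theorem to describe rational motivic cohomology in weight three. We also refer to \cite{Bol} for the degree next to Milnor $K$-theory. Here we use the rank filtration in every weight below $\ell$, after dividing out the action of line bundles. We do not need to compute any of its layers.

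Section 2 collects what we need on graded algebras and on the two filtrations of $K$-theory. Section 3 contains the key step, Theorem~\ref{thm:key}: modulo units, motivic cohomology classes of degree at least two are decomposable. In Section 4, we add a five-term identity and the connectivity of matching complexes, and deduce Theorems A and B (= Theorem~\ref{thm:main}).

\section{Preliminaries}

Both theorems are trivial for $\ell\leq 3$, so we assume that $\ell\geq 5$. We work in $\infty$-categories. Tensor products of spectra and of their modules are derived, and $\Sph$ denotes the sphere spectrum. For a real number $c$, a spectrum is \emph{$c$-connective} if $\pi_d$ vanishes for all $d<c$.

\subsection{Indecomposables}\label{sec:ind}

For an augmented $E_\infty$-algebra $B$ over $\Sph$ or $k$, denote by $Q(B)$ its derived indecomposables. The functor $Q$ preserves colimits, and $Q(\Sym W)=W$ for the free algebra on $W$. The homotopy groups of $\Sym^j W=(W^{\otimes j})_{h\Sigma_j}$ over $k$ form the graded symmetric power of $\pi_*W$, provided that $j<\ell$.

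Recall that $B$ carries a functorial multiplicative \emph{adic filtration}; see \cite{HH, KP, BrM}. Here $\Fil^0B=B$, $\Fil^1B$ is the augmentation ideal, and $\gr B=\Sym Q(B)$. For a filtered $E_\infty$-algebra $C$, any map $\Fil^1B\to \Fil^1C$ of non-unital algebras extends canonically to a map of filtered algebras $B\to C$. If $\Fil^1B$ is $1$-connective, then $\Fil^mB$ is $m$-connective.

By a \emph{graded algebra}, we mean an $E_\infty$-algebra $B=\bigoplus_{n\geq 0}B_n$ in graded $k$-module spectra with $B_0=k$. The index $n$ is the weight. For a map $B'\to B$ of graded algebras, there is a cofiber sequence
\begin{align}\label{equ:cofib}
Q(B')\longrightarrow Q(B)\longrightarrow Q(B\otimes_{B'}k).
\end{align}

\begin{lem}\label{lem:fil}
Let $B$ be a graded algebra and $n\geq 1$. Then the following statements hold.
\begin{enumerate}
\item The fiber of $B_n\to Q(B)_n$ has a finite filtration with quotients $(\Sym^jQ(B))_n$ for $2\leq j\leq n$. These involve $Q(B)$ only in weights less than $n$.
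\item Let $B'\to B$ be a map of graded algebras and $C=B\otimes_{B'}k$. Then the fiber of $B_n\to C_n$ has a finite filtration with quotients $C_a\otimes B'_{n-a}$ for $0\leq a<n$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), use the adic filtration, whose $j$-th step lives in weights at least $j$. For (2), filter $B'$ by the ideals $B'_{\geq m}$ and apply $B\otimes_{B'}-$.
\end{proof}

We record two consequences of (1), both by induction on the weight. A map which is an equivalence in weights at most $n$ induces an equivalence on $Q(-)_n$. If every $B_a$ is $a$-connective, then so is every $Q(B)_a$.

\subsection{The motivic filtration}\label{sec:mot}

Let $k_0$ be the prime field of $F$. A \emph{presheaf} will mean a presheaf on the category of connected smooth affine $k_0$-schemes. Since $k_0$ is perfect, $F$ is the filtered union of its smooth $k_0$-subalgebras. The value of a presheaf at $F$ is defined as the corresponding colimit. Evaluation at $F$ commutes with colimits, tensor products and $Q$.

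Fix an integer $q$ which is a primitive root modulo $\ell$. Denote by $K$ the presheaf of algebraic $K$-theory spectra with $q$ inverted. Line bundles give a map of $E_\infty$-rings $\Sph[B\Gm]\to K$. We use the following known facts.

\begin{enumerate}
\item[(M1)] The slice filtration makes $K=\Fil^0K$ a filtered $E_\infty$-ring with $\gr^mK=\mathbb{Z}[1/q](m)[2m]$, compatibly with products. The spectrum $\Fil^mK(F)$ is $m$-connective. See \cite{Lev, GRSO}.

\item[(M2)] There is an endomorphism $\psi$ of the filtered $E_\infty$-ring $K$ which is compatible with the $q$-th power map of $B\Gm$, and which acts on $\gr^mK$ as $q^m$.

\item[(M3)] There are classes $x_i\in H^{2i-1}(\GL_r,\mathbb{Z}(i))$ for $1\leq i\leq r$ with the following property. For every smooth $X$, the motivic cohomology of $X\times \GL_r$ with coefficients in $k$ is free over that of $X$, on the square-free monomials in the $x_i$. See \cite{Pus, Wil}.
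\end{enumerate}

In (M2), $\psi$ is the Adams operation. We recall its construction. The motivic $E_\infty$-ring representing $K$-theory is $\Sigma_+^\infty B\Gm[\beta^{-1}]$ by \cite{GS}. The $q$-th power map sends the Bott element $\beta$ to $q\beta$. Hence it induces an $E_\infty$-endomorphism once $q$ is inverted. This endomorphism preserves the slice filtration and is the identity on the zeroth slice, so it acts as $q^m$ on the $m$-th slice.

We define two presheaves of graded algebras:
$$A=\gr K\otimes_{\mathbb{Z}[1/q]}k, \qquad N=A\otimes_{\Sym (A_1)}k.$$
Thus $\pi_dA_n(X)=H^{2n-d}(X,\mathbb{Z}/\ell(n))$, and $A_n$ is $n$-connective on fields. We have $N_1=0$, and by (\ref{equ:cofib}),
\begin{align}\label{equ:QN}
Q(N)_n\simeq Q(A)_n \quad \mbox{for } n\geq 2.
\end{align}

\subsection{The rank filtration}

Let $Y=\coprod_{r\geq 0} B\GL_r$ be the presheaf of groupoids of finitely generated free modules, with the direct sum. Its $\Gamma$-space sends a finite pointed set $I_+$ to $Y^I$. Let $Y^{\leq r}$ be the sub-$\Gamma$-space of tuples of total rank at most $r$. Set
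$$K^{\leq r}=\operatorname{colim}_j\; \Sigma^{-j}\Sigma^\infty Y^{\leq r}(S^j).$$
This is the direct sum version of the filtration in \cite{Rog}. Tensoring with modules of rank one preserves ranks and direct sums. So each $K^{\leq r}$ is an $\Sph[B\Gm]$-module. There is an $\Sph[B\Gm]$-linear map $\operatorname{colim}_rK^{\leq r}\to K$, which is an equivalence at $F$ after inverting $q$.

The quotient $K^{\leq r}(F)/K^{\leq r-1}(F)$ is the rank $r$ part of the infinite bar construction of the graded $E_\infty$-space $Y(F)$. Its homology is therefore the $E_\infty$-homology of $Y(F)$ in rank $r$; see \cite[Section 13]{GKRW1}. In these terms, the result of \cite{GKRW2} that we need reads as follows.

\begin{thm}[Galatius--Kupers--Randal-Williams]\label{thm:GKRW}
Let $F$ be an infinite field and $r\geq 2$. The integral homology of $K^{\leq r}(F)/K^{\leq r-1}(F)$ vanishes in degrees less than $2r-2$. In degree $2r-2$, it is $\mathbb{Z}/p$ if $r$ is a power of a prime $p$, and is zero otherwise.
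\end{thm}

\section{Motivic cohomology modulo units}

In this section, $F$ is any infinite field, and we fix a weight $n$ with $2\leq n\leq \ell-2$. Consider the presheaves of $k$-modules
$$M=K\otimes_{\Sph[B\Gm]}k, \qquad M^{\leq r}=K^{\leq r}\otimes_{\Sph[B\Gm]}k.$$
We first study $M$ by means of the motivic filtration, and then by means of the rank filtration.

\begin{prop}\label{prop:surj}
There is a map $M\to N_n$ of presheaves of $k$-modules such that $\pi_dM(F)\to \pi_dN_n(F)$ is surjective for all $d\leq 2n-2$.
\end{prop}

\begin{proof}
Give $\Sph[B\Gm]$ its adic filtration. Its augmentation ideal maps canonically to $\Fil^1K$, because $\gr^0K$ is discrete and a line bundle has rank one. Hence $\Sph[B\Gm]\to K$ is a filtered map, compatible with $\psi$. Placing $k$ in filtration zero, we obtain a filtration on $M$ and a filtered endomorphism $\psi$. By (M1) and Subsection~\ref{sec:ind}, $\Fil^mM(F)$ is $m$-connective.

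The indecomposables of $\Sph[B\Gm]$ form the Eilenberg--MacLane presheaf $G=\Sigma\Gm$; see \cite{BM}. So we have
\begin{align}\label{equ:grM}
\gr M=(\gr K\otimes k)\otimes_{\Sym(G\otimes k)}k.
\end{align}
The map $\gr K\otimes k\to A$ induces a map $\gr M\to N$. At $F$, the map $G\to \gr^1K$ is an equivalence after inverting $q$, since both sides only have $\pi_1=F^\times[1/q]$. The fiber of $\mathbb{Z}\otimes_\Sph k\to k$ is $(2\ell-2)$-connective. So the same holds at $F$ for $\gr K\otimes k\to A$, and then for $\gr M\to N$. In particular, $\pi_d\gr^nM(F)\to \pi_dN_n(F)$ is surjective for $d\leq 2n-2$. It remains to construct a map $\rho\colon M\to \gr^nM$ which is surjective in this range.

The endomorphism $\psi$ acts on $G$ as $q$, and hence on $\Sym^a(G\otimes k)$ as $q^a$. The bar construction for (\ref{equ:grM}) gives a finite $\psi$-stable filtration of $\gr^mM$. On each of its quotients, $\psi$ acts as $q^m$ by (M2). So $\psi-q^m$ is nilpotent on the presheaf $\gr^mM$. Choose $e$ such that $(\psi-q^m)^e$ is null on $\gr^mM$ for all $m\leq 2n$, and set
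$$f(t)=\prod_{0\leq m<n}(t-q^m)^e\in k[t].$$
Then $f(\psi)$ is null on $M/\Fil^nM$. Consequently, the endomorphism $f(\psi)$ of $M/\Fil^{n+1}M$ factors through $\iota\colon \gr^nM\to M/\Fil^{n+1}M$. Precomposing such a factorization with the projection from $M$, we obtain $\rho$.

Now evaluate at $F$, and let $y\in \pi_d\gr^nM$ with $d\leq 2n-2$. Since $q$ has order $\ell-1$ and $n\leq \ell-2$, we have $q^m\neq q^n$ in $k$ for all $m\neq n$ with $0\leq m\leq 2n$. This has three consequences.

First, $f(\psi)$ is bijective on $\pi_d\gr^nM$. Second, $\iota$ is injective on $\pi_d$, because its kernel is a quotient of $\pi_{d+1}(M/\Fil^nM)$, which is killed by $f(\psi)$. Third, the boundary of $y$ in $\pi_{d-1}\Fil^{n+1}M$ is zero. Indeed, $\Fil^dM$ is $d$-connective, so this group is killed by $\prod_{n<m<d}(\psi-q^m)^e$, whereas $y$ is killed by $(\psi-q^n)^e$.

Thus $y$ lifts to $\pi_d\Fil^nM$. Let $x\in\pi_dM$ be the image of a lift. Then $\iota\rho(x)=f(\psi)\iota(y)=\iota(f(\psi)y)$, and so $\rho(x)=f(\psi)y$. This proves the surjectivity of $\rho$.
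\end{proof}

The next proposition expresses that bundles of rank less than $n$ have no indecomposable characteristic classes of weight $n$.

\begin{prop}\label{prop:null}
Every map $M^{\leq n-1}\to Q(N)_n$ of presheaves of $k$-modules is null.
\end{prop}

\begin{proof}
Write $Q_n=Q(N)_n$, which is $Q(A)_n$ by (\ref{equ:QN}). Let $X$ be a finite product of groups $\GL_r$ with $r<n$. The classes in (M3) define a map
$$A(k_0)\otimes \Sym W\longrightarrow A(X),$$
where $W$ is concentrated in homotopy degree one and in weights $1,\dots,n-1$. In weights less than $\ell$, the homotopy of $\Sym W$ is an exterior algebra. So this map is an equivalence in those weights by (M3). Since $W_n=0$, we infer that
\begin{align}\label{equ:const}
Q_n(k_0)\stackrel{\sim}\longrightarrow Q_n(X).
\end{align}

Let $\mathcal{W}$ be the class of maps $u$ of presheaves such that $\operatorname{Map}(u,Q_n)$ is an equivalence of spectra. It is closed under shifts and colimits. By (\ref{equ:const}) and the Yoneda lemma, it contains the maps $k[X]\to k$ to the constant presheaf, for all $X$ as above.

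In the definition of $M^{\leq n-1}$, replace $Y$ by the monoid $\mathbb{N}$ via the rank, and replace $B\Gm$ by a point. We obtain a map
$$u\colon M^{\leq n-1}\longrightarrow \mathrm{Sp}^{n-1}\otimes k$$
to a constant presheaf, where $\mathrm{Sp}^{n-1}$ is the spectrum formed by the $(n-1)$-st symmetric products of spheres. The relative tensor product, the spectrum of a $\Gamma$-space and $B\GL_r=|\GL_r^\bullet|$ are all formed by colimits and shifts. Only groups $\GL_r$ with $r<n$ occur in them; this includes $\Gm$, as $n\geq 2$. So $u$ belongs to $\mathcal{W}$.

As $n-1<\ell$, the $k$-homology of $(S^j)^{n-1}/\Sigma_{n-1}$ consists of the coinvariants of that of $(S^j)^{n-1}$. Below degree $2j$, it is the homology of $S^j$. Hence $\mathrm{Sp}^{n-1}\otimes k\simeq k$. Therefore, the homotopy classes of maps $M^{\leq n-1}\to Q_n$ form the group $\pi_0Q_n(k_0)$. This group is zero, since $Q(A(k_0))_n$ is $n$-connective.
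\end{proof}

The two propositions yield the key result.

\begin{thm}\label{thm:key}
Let $F$ be an infinite field and $2\leq n\leq \ell-2$. Then the canonical map
$$\pi_dN_n(F)\longrightarrow \pi_dQ(N)_n(F)$$
is zero for all $d\leq 2n-2$.
\end{thm}

\begin{proof}
We have $M(F)=\operatorname{colim}_rM^{\leq r}(F)$, and
$$M^{\leq r}(F)/M^{\leq r-1}(F)=\big((K^{\leq r}(F)/K^{\leq r-1}(F))\otimes k\big)\otimes_{k[BF^\times]}k.$$
By Theorem~\ref{thm:GKRW}, this quotient is $2n$-connective for $r>n$. For $r=n$, it is $(2n-1)$-connective, because $\ell$ does not divide $n$. So $\pi_dM^{\leq n-1}(F)\to\pi_dM(F)$ is surjective for $d\leq 2n-2$.

By Proposition~\ref{prop:surj}, the composition $M^{\leq n-1}\to M\to N_n$ is then surjective on $\pi_d$ at $F$ in this range. Its further composition with $N_n\to Q(N)_n$ is null by Proposition~\ref{prop:null}.
\end{proof}

\section{Syzygies of the Milnor ring}

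From now on, $F$ is an infinite field which contains a primitive $\ell$-th root of unity or has characteristic $\ell$. We write $A$ and $N$ for their values at $F$.

\subsection{Passing to the Milnor ring}

\begin{lem}\label{lem:milnor}
There is a graded algebra $\bar A$ with $N\simeq \bar A\otimes_{\Sym(\bar A_1)}k$ such that $\bar A_1$ is $1$-connective and, for $n<\ell$,
$$\pi_{n+i}(k\otimes_{\bar A}k)_n\simeq \Tor^R_{i,n}, \qquad \pi_{n+j}N_n\simeq \Tor_j^\Lambda(R,k)_n.$$
The second isomorphism respects products.
\end{lem}

\begin{proof}
In characteristic $\ell$, we have $\pi_*A=R$ with $R_n$ in homotopy degree $n$ by \cite{GL}. We set $\bar A=A$.

Otherwise, a root of unity gives a class $\tau\in\pi_2A_1$, and $\pi_*A=R[\tau]$ by \cite{Voe}. We set $\bar A=A\otimes_{\Sym(\tau)}k$. In weights less than $\ell$, we have $\pi_*\Sym(\tau)=k[\tau]$, and hence $\pi_*\bar A=R$. The formula for $N$ follows by composing pushouts, since $\bar A_1$ is the cofiber of $\tau$.

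In both cases, $\bar A_1=\Sigma V$. For $n<\ell$, the weight $n$ parts of $\bar A$ and of $\Sym(\bar A_1)$ are concentrated in homotopy degree $n$. Graded modules with this property form the heart of a $t$-structure which is compatible with the tensor product. So, after discarding the weights at least $\ell$, these two algebras are the ordinary graded-commutative algebras $R$ and $\Lambda$. The assertions follow.
\end{proof}

The following lemma is a counterpart of Goncharov's weight four element whose cobracket involves two dilogarithms \cite{Gon}. Compare also the resolutions of Orlik--Solomon algebras in \cite{SS}.

\begin{lem}\label{lem:five}
The product $\pi_3N_2\otimes \pi_3N_2\to \pi_6N_4$ is zero.
\end{lem}

\begin{proof}
Let $P\subseteq \Lambda^2V$ be the span of the elements $s(x)=x\wedge(1-x)$ for $x\neq 0,1$. Since $\ell$ is odd, $R=\Lambda/(P)$ and $\Tor_1^\Lambda(R,k)=P$. Let $Z$ be the kernel of the multiplication $\Lambda\otimes P\to\Lambda$. Then $\Tor_2^\Lambda(R,k)=Z/\Lambda_{+}Z$. Up to sign, the product of $s,s'\in P$ is the class of the Koszul syzygy $s\otimes s'-s'\otimes s$. By Lemma~\ref{lem:milnor}, it suffices to show that this syzygy lies in $\Lambda_+Z$ for $s=s(x)$ and $s'=s(y)$.

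If $xy=1$, then $s'=-s$ and the syzygy is zero. Otherwise, set
$$x_0=\frac{1-x}{1-xy},\quad x_1=x,\quad x_2=1-xy,\quad x_3=y,\quad x_4=\frac{1-y}{1-xy}.$$
With indices modulo $5$, we have $1-x_i=x_{i-1}x_{i+1}$. Let $e_i\in V$ be the class of $x_i$. Then $s_i=s(x_i)=e_i(e_{i-1}+e_{i+1})$, and $\sum_i s_i=0$.

Let $J_i\subseteq\Lambda$ be the ideal generated by $e_i$ and $e_{i-1}+e_{i+1}$. Both generators annihilate $s_i$. Hence $\omega'\otimes s_i\in\Lambda_+Z$ for every $\omega'\in J_i\cap \Lambda^2V$. Consider
$$\omega=e_0e_1+e_0e_3+e_3e_1+e_1e_4+e_3e_4.$$
Substituting $e_i=0$ and $e_{i+1}=-e_{i-1}$, we find that
\begin{align*}
\omega&\equiv 0 \pmod{J_i} \quad \mbox{for } i=0,2,4,\\
\omega&\equiv e_0e_3+e_3e_4\equiv s_3 \pmod{J_1},\\
\omega&\equiv e_0e_1+e_1e_4\equiv -s_1 \pmod{J_3}.
\end{align*}
Therefore, $\Lambda_+Z$ contains the element
$$\omega\otimes(s_0+s_2+s_4)+(\omega-s_3)\otimes s_1+(\omega+s_1)\otimes s_3=s_1\otimes s_3-s_3\otimes s_1.$$
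This is the required syzygy.
\end{proof}

\subsection{The vanishing line}

Set $B=\pi_3N_2$ and $U=\Sigma^3B$, placed in weight two. Choose a map $U\to N_2$ which is the identity on $\pi_3$. The module $\Sym^2U$ is concentrated in homotopy degree six, and its map to $N_4$ is null by Lemma~\ref{lem:five}. So $\Sym U\to N$ extends to a map of graded algebras
$$T=\Sym U\otimes_{\Sym(\Sym^2U)}k\longrightarrow N.$$
By (\ref{equ:cofib}), we have $Q(T)=U\oplus \Sigma\Sym^2U$, which lives in weights two and four.

Recall that the \emph{matching complex} $\mathcal{M}_w$ has as its simplices the sets of pairwise disjoint edges in the complete graph on $w$ vertices. It is $(\lfloor (w+1)/3\rfloor-2)$-connected by \cite{BLVZ}. Its relation to the Koszul complex below is classical; see \cite{Wac}.

\begin{lem}\label{lem:match}
For $n<\ell$, the module $T_n$ is $(5n-1)/3$-connective.
\end{lem}

\begin{proof}
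We have $T_n=0$ for odd $n$, so let $n=2w$. In weights less than $\ell$, the homotopy of $\Sym U$ is the exterior algebra on $B$, and that of $\Sym(\Sym^2U)$ is the polynomial algebra on $\Lambda^2B$. The K\"unneth spectral sequence for $\pi_*T_n$ therefore starts with the homology of the Koszul complex whose $j$-th term is
$$\Lambda^{w-2j}B\otimes \Lambda^j(\Lambda^2B).$$
This term contributes to homotopy degree $3w+j$.

The Koszul complex is obtained from the augmented oriented chain complex of $\mathcal{M}_w$ by applying $(B^{\otimes w}\otimes \mathrm{sgn})\otimes_{k[\Sigma_w]}-$. Here the $j$-th term corresponds to matchings with $j$ edges. This functor is exact, because $w<\ell$. So the homology vanishes for $j<\lfloor (w+1)/3\rfloor$. Finally,
$$3w+\lfloor (w+1)/3\rfloor\geq (10w-1)/3=(5n-1)/3. \qedhere$$
\end{proof}

\begin{prop}\label{prop:line}
Let $2\leq n\leq \ell-2$. Then the following statements hold.
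\begin{enumerate}
\item The module $Q(N)_n$ is $\min\{2n-1,(5n+2)/3\}$-connective.
\item The module $N_n$ is $(5n-1)/3$-connective.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E_n$ be the fiber of $N_n\to Q(N)_n$. By Theorem~\ref{thm:key}, the boundary map
\begin{align}\label{equ:inj}
\pi_dQ(N)_n\longrightarrow\pi_{d-1}E_n \quad \mbox{is injective for } d\leq 2n-2.
\end{align}
Set $C=N\otimes_Tk$. We prove (1) by induction on $n$, together with the following claim:
\begin{align}\label{equ:claim}
Q(C)_n \mbox{ is } 5n/3\mbox{-connective}.
\end{align}
Note that $Q(N)_1=0=Q(C)_1$.

By Lemma~\ref{lem:fil}(1), we have $E_2=0=E_3$. So $N_2=Q(N)_2$ is $3$-connective and $Q(N)_3$ is $5$-connective by (\ref{equ:inj}). Next, $E_4=\Sym^2N_2$ is $6$-connective, and hence $Q(N)_4$ is $7$-connective. This proves (1) for $n\leq 4$.

We compute $Q(C)$ in these weights by (\ref{equ:cofib}). The cofiber $Q(C)_2$ of $U\to N_2$ is $4$-connective. We have $Q(C)_3=Q(N)_3$. The cofiber $Q(C)_4$ of $\Sigma\Sym^2U\to Q(N)_4$ is $7$-connective. This proves (\ref{equ:claim}) for $n\leq 4$.

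Let $n\geq 5$. Then $Q(N)_n=Q(C)_n$, and the map $N_n\to Q(N)_n$ factors as
$$N_n\longrightarrow C_n\longrightarrow Q(C)_n.$$
By the induction hypothesis and Lemma~\ref{lem:fil}(1), the fiber of the second map is $5n/3$-connective, and $C_a$ is $5a/3$-connective for $a<n$. By Lemmas~\ref{lem:fil}(2) and \ref{lem:match}, the fiber of the first map is $(5n-1)/3$-connective. So $E_n$ is $(5n-1)/3$-connective, and (1) follows from (\ref{equ:inj}). Since $2n-1\geq 5n/3$, we also obtain (\ref{equ:claim}). This completes the induction.

By (\ref{equ:claim}), the module $C_a$ is $5a/3$-connective for all $a\leq \ell-2$. Then (2) follows from Lemmas~\ref{lem:fil}(2) and \ref{lem:match}.
\end{proof}

We can now prove Theorems A and B. In the following statement, $F$ may also be finite.

\begin{thm}\label{thm:main}
Let $F$ be a field which contains a primitive $\ell$-th root of unity or has characteristic $\ell$, and let $1\leq n\leq \ell-2$. Then the following statements hold.
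\begin{enumerate}
\item We have $\Tor^R_{i,n}=0$ if $i<n$ and $3i\leq 2n+4$.
\item We have $\Tor_j^\Lambda(R,k)_n=0$ if $3j\leq 2n-2$.
\end{enumerate}
\end{thm}

\begin{proof}
If $F$ is finite, then $R=\Lambda$ and $\dim V\leq 1$, so both statements hold. Assume that $F$ is infinite. Statement (2) follows from Lemma~\ref{lem:milnor} and Proposition~\ref{prop:line}(2), the case $n=1$ being trivial.

For (1), set $b(a)=\min\{2a,(5a+5)/3\}$. By (\ref{equ:cofib}), the graded algebra $k\otimes_{\bar A}k$ has indecomposables $\Sigma Q(\bar A)$. We have $Q(\bar A)_1=\bar A_1$ and $Q(\bar A)_a=Q(N)_a$ for $a\geq 2$. Hence $\Sigma Q(\bar A)_a$ is $b(a)$-connective for $1\leq a\leq n$ by Proposition~\ref{prop:line}(1).

Suppose that $a_1+\cdots+a_m=n$ with all $a_t\geq 1$. Then $\sum_t b(a_t)\geq b(n)$. This is clear if $b(a_t)=2a_t$ for every $t$. Otherwise, one summand equals $(5a_t+5)/3$, and each of the others is at least $5a_t/3$.

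By Lemma~\ref{lem:fil}(1), we conclude that $(k\otimes_{\bar A}k)_n$ is $b(n)$-connective. By Lemma~\ref{lem:milnor}, this means that $\Tor^R_{i,n}=0$ for $n+i<b(n)$, which is (1).
\end{proof}

For $n\leq 7$, every $i<n$ satisfies $3i\leq 2n+4$. This gives the last assertion of Theorem A.

\subsection{An application to Galois groups}

Assume that $F$ contains a primitive $\ell$-th root of unity. Let $\mathcal{G}$ be the Galois group of its maximal $\ell$-extension, and let $I$ be the augmentation ideal of $k[[\mathcal{G}]]$. Recall that $H^*(\mathcal{G},k)=R$ by the norm residue theorem, and that $\bigoplus_s\Tor^R_{s,s}$ is the graded dual of the quadratic dual algebra $R^!$.

\begin{cor}\label{cor:galois}
For $s\leq \min\{8,\ell-1\}$, the continuous dual of $I^s/I^{s+1}$ is $\Tor^R_{s,s}$. In other words, the graded algebra $\bigoplus_sI^s/I^{s+1}$ agrees with the completed quadratic dual of $R$ in these degrees.
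\end{cor}

\begin{proof}
Filter the bar construction on the normalized continuous cochains of $\mathcal{G}$ by the length of tensors. It lives in non-negative cohomological degrees. Its zero-cocycles of length at most $s$ form the continuous dual of $k[[\mathcal{G}]]/I^{s+1}$.

The second page of the resulting spectral sequence consists of the groups $\Tor^R_{s,n}$, placed in degree $n-s$. So the dual of $I^s/I^{s+1}$ is the subspace of permanent cycles in $\Tor^R_{s,s}$. For $r\geq 2$, the differential $d^r$ maps this group to a subquotient of $\Tor^R_{s-r,\,s-r+1}$. The latter has weight at most $\min\{7,\ell-2\}$, so it is zero by Theorem~\ref{thm:main}(1).
\end{proof}

\begin{rem}
The two limitations of Theorem A have different origins. The bound $n\leq \ell-2$ separates the eigenvalues of the Adams operation in Proposition~\ref{prop:surj}, and keeps all symmetric groups involved of order prime to $\ell$. The slope comes from products in $N$. Theorem~\ref{thm:key} shows that the classes of low homotopy degree are decomposable, but gives no information on the relations among decomposable classes. Lemma~\ref{lem:five} controls these only for two factors of weight two.
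\end{rem}

\end{document}
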